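\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{maintheorem}{Main Theorem}

\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\pb}{\bar{\mathbb{P}}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\Lim}{\mathrm{lim}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\res}{\upharpoonright}
\newcommand{\up}{^{\uparrow}}
\newcommand{\cat}{{}^{\frown}}
\newcommand{\BA}{\textsf{BA}}
\newcommand{\MA}{\textsf{MA}}

\begin{document}

\title{The Consistency of the Higher Baumgartner's Axiom}
\author{Claude}
\date{Autonomous unpublished manuscript}


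\begin{abstract}
Relative to a $\Pi^2_1$-indescribable cardinal, we prove that the principle $(**)$ of Moore and Todor\v{c}evi\'{c} is consistent with \textsf{CH}. Equivalently, Krueger's properties $(A)$ and $(B)$ can hold simultaneously in a model of \textsf{CH}. Hence it is consistent with Martin's axiom and $2^\omega=\omega_3$ that all $\omega_2$-dense sets of reals without endpoints are isomorphic, which answers a question of Baumgartner. Both conclusions require large cardinals, since each implies that $\omega_2$ is weakly compact in $L$.
\end{abstract}

\maketitle

\section{Introduction}

A set of reals is \emph{$\kappa$-dense} if it has exactly $\kappa$ points between any two of its points. Let $\BA_\kappa$ say that there is only one $\kappa$-dense set of reals without endpoints, up to order isomorphism. Baumgartner proved the consistency of $\BA_{\omega_1}$ \cite{B1} and asked about that of $\BA_{\omega_2}$ \cite{B2}. Following \cite{K}, we call the latter statement the \emph{higher Baumgartner's axiom}. Abraham, Rubin, and Shelah \cite{ARS} obtained $\BA_{\omega_1}$ with a large continuum, but left Baumgartner's question open.

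Moore and Todor\v{c}evi\'{c} \cite{MT} reduced the question to a statement $(**)$ about functions on $\omega_2$. If $(**)$ holds, $2^\omega\le\omega_2$, and $2^{\omega_2}=\omega_3$, then $\BA_{\omega_2}$ holds in a c.c.c.\ extension. At about the same time Neeman announced a consistency proof for $\BA_{\omega_2}$ from large cardinals (see \cite[Section 5]{CCM} and \cite[Section 5]{MT}). To our knowledge that proof has not appeared, and both consistency problems are recorded as unresolved in \cite{K}.

The closest earlier result is due to Krueger \cite{K}. He decomposed $(**)$ into two properties $(A)$ and $(B)$, the first of which was known to be consistent with \textsf{CH}, and proved that the second is consistent with \textsf{CH} too. The two models are different, and he left open whether they can be combined. In this article we obtain both properties in one model.

\begin{maintheorem}
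Suppose that there is a $\Pi^2_1$-indescribable cardinal.
\begin{enumerate}
\item Some $\omega_1$-closed forcing forces \textsf{CH}, $2^{\omega_2}=\omega_3$, and $(**)$. In particular, it forces both $(A)$ and $(B)$.
\item In a further c.c.c.\ extension, $2^\omega=\omega_3$, Martin's axiom holds, and $\BA_\kappa$ holds for every uncountable $\kappa<2^\omega$.
\end{enumerate}
\end{maintheorem}

Every measurable cardinal is $\Pi^2_1$-indescribable, and such cardinals can also exist in $L$ (see \cite[Section 6]{Kan}). Although $(A)$ and $(B)$ are separately consistent relative to \textsf{ZFC}, neither part of the Main Theorem can be proved without a large cardinal. We show in Section \ref{lower} that $(**)$, and likewise $\MA_{\omega_2}+\BA_{\omega_2}$, implies the failure of $\Box(\omega_2)$.

Rather than treating $(A)$ and $(B)$ separately, we force $(**)$ directly while collapsing the large cardinal $\kappa$ to $\omega_2$. The whole difficulty lies in preserving $\kappa$. We compare the iteration with its own analogue at a smaller cardinal $\theta$, and amalgamate a condition with a reflected copy of it one ordinal at a time. Each step creates infinitely many new obligations at earlier coordinates, but a pressing down argument shows that the process stops.

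Several ingredients come from earlier work. Separating the working part of a condition by models is Todor\v{c}evi\'{c}'s idea \cite{T2}, and side conditions in iterations were used by Neeman \cite{N}. Our master conditions, which put the height of a model on all of its coordinates, are patterned on those of \cite{K}. The use of indescribability to amalgamate countable conditions with matching lower parts goes back to Laver and Shelah \cite{LS}. Genericity for the smaller iteration is a relative of Mitchell's strong genericity \cite{M}.

\section{Combinatorial Properties}

\begin{defn}[\cite{MT}]
The principle $(**)$ says that whenever $\Fcal$ is a set of at most $\omega_2$ injections from $\omega_2$ to $\omega_2$, there is an injection $h:\omega_2\to\omega_2$ with the following property. For each $f\in\Fcal$ there is a countable set $D$ such that:
\begin{enumerate}
\item $f(\alpha)\ne h(\alpha)$ for all $\alpha\in\omega_2\setminus D$;
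\item $f(h(\alpha))\ne h(\beta)$ for all distinct $\alpha,\beta\in\omega_2\setminus D$.
\end{enumerate}
The principle $(*)$ is obtained by omitting (2).
\end{defn}

Property $(A)$ says that for any $\omega_2$ clubs of $\omega_1$, some club is contained in each of them modulo a countable set. Property $(B)$ says that there are bijections $\pi_\beta:\beta\to\omega_1$, for $\omega_1\le\beta<\omega_2$, such that the following holds for each injection $f:\omega_1\to\omega_1$. There are an injection $h:\omega_2\to\omega_2$ and stationarily many $\beta$ of cofinality $\omega_1$, closed under $h$, such that for distinct $\alpha,\gamma<\beta$ outside some countable set, the images under $\pi_\beta$ of $\{\alpha,h(\alpha)\}$ and $\{h(\alpha),h(\gamma)\}$ are sets $x$ with $f(\min x)<\max x$. We use these properties only through the next theorem.

\begin{thm}[{\cite[Lemma 2.6]{K}}]\label{AB}
$(**)$ holds if and only if both $(A)$ and $(B)$ hold.
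\end{thm}

\begin{thm}[\cite{MT}]\label{MTthm}
If $(**)$ holds, $2^\omega\le\omega_2$, and $2^{\omega_2}=\omega_3$, then some c.c.c.\ forcing forces $2^\omega=\omega_3$, $\MA_{\omega_2}$, $\BA_{\omega_1}$, and $\BA_{\omega_2}$.
\end{thm}

In this article, a \emph{graph} on an ordinal $\lambda$ is a symmetric relation $\Gamma\subseteq\lambda\times\lambda$ in which the set $\Gamma(\alpha)$ of points adjacent to $\alpha$ is always countable. An ordinal $\xi$ is \emph{closed under} $\Gamma$ if $\Gamma(\alpha)\subseteq\xi$ for all $\alpha<\xi$. For a partial function $g$ on $\lambda$, a point $a\in\dom(g)$ is \emph{$\Gamma$-free in $g$} if it is adjacent neither to $g(a)$ nor to any other member of $\dom(g)$. We say that $g$ is \emph{almost $\Gamma$-free} if all but countably many members of $\dom(g)$ are $\Gamma$-free in $g$.

\begin{lemma}\label{graphs}
Suppose that for any $\omega_2$ graphs on $\omega_2$, there is a partial function from $\omega_2$ onto $\omega_2$ which is almost free for each of them. Then $(**)$ holds.
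\end{lemma}

\begin{proof}
Given $\Fcal$, take such a function $g$ for the graphs $f\cup f^{-1}$, where $f\in\Fcal$. Choose $h$ with $g(h(\alpha))=\alpha$ for all $\alpha$. For $f\in\Fcal$, the set $D$ of those $\alpha$ for which $h(\alpha)$ is not $(f\cup f^{-1})$-free in $g$ is as required.
\end{proof}

\section{The Definition of the Forcing Iteration}

Throughout, $S$ is the class of inaccessible cardinals of the ground model $V$. For a set of ordinals $E$, let $\Lim(E)$ be the set of $\xi>0$ with $\sup(E\cap\xi)=\xi$. Since we will run the same definition at two cardinals, we give it for an arbitrary $\lambda\in S$.

The iteration starts with $\Col(\omega_1,{<}\lambda)$. Each later coordinate adds a regressive function $g$ from a subset of $S\cap\lambda$ onto $\lambda$, by countable approximations. The domain of $g$ lies in a generic set of \emph{markers}. A condition makes two promises: that future points will be free for a certain graph, and that all markers will be limit points of a certain club.

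\begin{defn}
An \emph{index system over $\lambda$} is a triple $\Jcal=(J,\lhd,\langle k_\sigma:\sigma\in J\rangle)$, where $J$ is a set of ordinals, $\lhd$ is a well-ordering of $J$, and $k_\sigma:\{\rho:\rho\lhd\sigma\}\to\lambda$ is injective. The \emph{stages} of $\Jcal$ are the members of $J$ together with a last stage $\infty$.
\end{defn}

Fix such a system. An \emph{atom} is either an element of a condition in $\Col(\omega_1,{<}\lambda)$, or a tuple $(\sigma,0,\alpha)$, $(\sigma,1,a)$, or $(\sigma,2,a,\alpha)$, with \emph{coordinate} $\sigma\in J$ and \emph{entries} $a,\alpha<\lambda$. For a set $s$ of atoms, let $c_s$ be the set of its collapse atoms, and let $s(\sigma)=(z_{s,\sigma},I_{s,\sigma},g_{s,\sigma})$, where
\begin{gather*}
z_{s,\sigma}=\{\alpha:(\sigma,0,\alpha)\in s\},\qquad I_{s,\sigma}=\{a:(\sigma,1,a)\in s\},\\
g_{s,\sigma}=\{(a,\alpha):(\sigma,2,a,\alpha)\in s\}.
\end{gather*}
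The members of $I_{s,\sigma}$ are the \emph{markers} of $s$ at $\sigma$. The sets $z_{s,\sigma}$ serve only for bookkeeping. We call $s$ \emph{consistent} if $c_s$ and all $g_{s,\sigma}$ are functions. The \emph{part below $\mu$} of a triple $(z,I,g)$ is $(z\cap\mu,I\cap\mu,g\res\mu)$.

\begin{defn}
A \emph{stem} is a consistent set $s$ of atoms such that:
\begin{enumerate}
\item $c_s$ and all $z_{s,\sigma}$ and $I_{s,\sigma}$ are countable, and only countably many $z_{s,\sigma}$ are non-empty;
\item $I_{s,\sigma}\subseteq S$ and $\dom(g_{s,\sigma})\subseteq I_{s,\sigma}\cap z_{s,\sigma}$;
\item $g_{s,\sigma}(a)\in z_{s,\sigma}\cap a$ for all $a\in\dom(g_{s,\sigma})$.
\end{enumerate}
\end{defn}

We require that initial segments of a promised club can be computed from initial segments of the generic object. This is made precise with infinitary formulas.

\begin{defn}
Let $\sigma\in J$ and let $\mu\le\lambda$ be in $S$. A \emph{$\mu$-formula at $\sigma$} is a propositional formula in $V$, built by negation and by conjunctions and disjunctions of size at most $\mu$. Its variables are the collapse atoms in $V_\mu$, and the atoms with entries below $\mu$ and with a coordinate $\rho\lhd\sigma$ such that $k_\sigma(\rho)<\mu$. A set $T$ of atoms makes a variable $x$ true when $x\in T$. A \emph{$\mu$-code at $\sigma$} is a sequence $\Phi=\langle\varphi_\alpha:\alpha<\mu\rangle\in V$ of such formulas, and we write $\Phi(T)=\{\alpha<\mu:T\models\varphi_\alpha\}$.
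\end{defn}

We now define forcings $\p_\delta$ by recursion on the stage $\delta$. Every condition has a stem, and $\dot T$ always names the union of the stems of the conditions in the generic filter.

\begin{defn}\label{conditions}
A condition $p\in\p_\delta$ consists of a set $\dom(p)\subseteq\{\sigma:\sigma\lhd\delta\}$ of size less than $\lambda$, a stem $s_p$ whose coordinates lie in $\dom(p)$, and, for each $\sigma\in\dom(p)$, nice $\p_\sigma$-names $\dot\Gamma_{p,\sigma}$ and $\dot E_{p,\sigma}$ for subsets of $\lambda\times\lambda$ and $\lambda$. Write $s_p(\sigma)=(z_{p,\sigma},I_{p,\sigma},g_{p,\sigma})$. Let $p\res\sigma$ be the result of deleting all coordinates $\rho\unrhd\sigma$. We require:
\begin{enumerate}
\item $p\res\sigma\in\p_\sigma$ for all $\sigma\lhd\delta$;
\item for $\sigma\in\dom(p)$, $p\res\sigma$ forces that $\dot\Gamma_{p,\sigma}$ is a graph, which is empty if $z_{p,\sigma}=\emptyset$, and that $\dot E_{p,\sigma}$ is a club in $\lambda$ with $I_{p,\sigma}\subseteq\Lim(\dot E_{p,\sigma})$;
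\item for $\sigma\in\dom(p)$ and $\mu\in S\cap\lambda$, there is a $\mu$-code $\Phi$ at $\sigma$ such that
\[
p\res\sigma\Vdash\ \mu\in\dot E_{p,\sigma}\rightarrow\dot E_{p,\sigma}\cap\mu=\Phi(\dot T);
\]
\item for each $\mu\in S\cap\lambda$, fewer than $\mu$ coordinates $\sigma\in\dom(p)$ are \emph{active below $\mu$}, which means that $I_{p,\sigma}\cap\mu\ne\emptyset$ or $p\res\sigma$ does not force $\mu\subseteq\dot E_{p,\sigma}$.
\end{enumerate}
For $\sigma\notin\dom(p)$, let $\dot\Gamma_{p,\sigma}$ and $\dot E_{p,\sigma}$ name $\emptyset$ and $\lambda$. If they do so for every $\sigma$, we call $p$ \emph{bare}.

Let $\Gamma_{p,\sigma}$ and $E_{p,\sigma}$ be the interpretations of these names by a generic filter on $\p_\sigma$. A triple $(z,I,g)$ \emph{obeys $p$ at $\sigma$} if $I\subseteq\Lim(E_{p,\sigma})$ and every member of $\dom(g)\setminus\dom(g_{p,\sigma})$ is $\Gamma_{p,\sigma}$-free in $g$.

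Let $q\le p$ if $\dom(p)\subseteq\dom(q)$, $s_p\subseteq s_q$, and for every $\sigma\in\dom(p)$, $q\res\sigma$ forces that $\dot\Gamma_{p,\sigma}\subseteq\dot\Gamma_{q,\sigma}$, that $\dot E_{q,\sigma}\subseteq\dot E_{p,\sigma}$, and that $s_q(\sigma)$ obeys $p$ at $\sigma$.
\end{defn}

When constructing conditions, we describe the graphs and clubs and leave the choice of nice names implicit.

\section{Basic Facts About the Iteration}

Obedience is inherited by smaller triples and is preserved by increasing unions. Suppose that $q\le p$ and $q\res\sigma$ is in the generic filter. Then any triple which contains $s_q(\sigma)$ and obeys $q$ at $\sigma$ also obeys $p$ at $\sigma$, by the symmetry of graphs. It follows that $\le$ is transitive.

If $\sigma\lhd\delta$, $p\in\p_\delta$, and $u\le p\res\sigma$ in $\p_\sigma$, let $u\cat p$ be the result of replacing $p\res\sigma$ by $u$. This is a condition below both $u$ and $p$. So $\p_\sigma$ is a regular suborder of $\p_\delta$, and any statement about the extension by $\p_\sigma$ which is forced by $p$ is forced by $p\res\sigma$. For a generic filter $G$ on $\p_\delta$, we write $G_\sigma=G\cap\p_\sigma$ and $T=\dot T^G$.

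\begin{lemma}\label{closed}
$\p_\delta$ is $\omega_1$-closed. A descending $\omega$-sequence has a lower bound, called its \emph{limit}, obtained by taking the unions of the domains, stems, and graphs, and the intersections of the clubs.
\end{lemma}

\begin{proof}
Argue by induction on $\delta$. For $\sigma\lhd\delta$, every member of $S$ has uncountable cofinality after forcing with $\p_\sigma$. So the intersection of the clubs at $\sigma$ is a club which has each marker as a limit point. For (3) of Definition \ref{conditions}, take conjunctions of codes. For (4), a coordinate which is active below $\mu$ in the limit is active below $\mu$ in some term of the sequence.
\end{proof}

\begin{lemma}\label{union}
Let $p,q\in\p_\delta$, and suppose that $s=s_p\cup s_q$ is consistent. Suppose also that for every $\sigma\in\dom(p)\cap\dom(q)$ and every generic filter on $\p_\sigma$ containing $p\res\sigma$ and $q\res\sigma$, the triple $s(\sigma)$ obeys both $p$ and $q$ at $\sigma$. Then $p$ and $q$ have a common extension with stem $s$.
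\end{lemma}

\begin{proof}
Take the unions of the domains and graphs and the intersections of the clubs. By induction on $\sigma$, the restriction of this object to $\sigma$ is a condition below $p\res\sigma$ and $q\res\sigma$. Clauses (3) and (4) are checked as in Lemma \ref{closed}.
\end{proof}

\begin{lemma}\label{cc}
$\p_\delta$ is $\lambda^+$-c.c.
\end{lemma}

\begin{proof}
By the $\Delta$-system lemma, among any $\lambda^+$ conditions there are two whose stems have the same collapse part and agree at all common coordinates. Apply Lemma \ref{union}.
\end{proof}

Next we show that the generic filter can be recovered from $T$. Suppose that, in some extension of $V$, $T'$ is a consistent set of atoms and $H_\sigma$ is a $V$-generic filter on $\p_\sigma$ for each $\sigma\lhd\delta$. Relative to these filters, say that $T'$ \emph{follows} $p\in\p_\delta$ if $s_p\subseteq T'$ and, for all $\sigma\in\dom(p)$, $p\res\sigma\in H_\sigma$ and $T'(\sigma)$ obeys $p$ at $\sigma$.

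\begin{lemma}\label{follow}
For each $p\in\p_\delta$ there is a dense open set $D_p\subseteq\p_\delta$ in $V$ such that whenever some $T'$ as above follows both $p$ and a condition $q\in D_p$, we have $q\le p$.
\end{lemma}

\begin{proof}
Put $q$ in $D_p$ if one of the following holds:
\begin{itemize}
\item $q\le p$;
\item $s_p\cup s_q$ is inconsistent;
\item for some $\sigma\in\dom(p)\cap\dom(q)$, $q\res\sigma$ forces that $(s_p\cup s_q)(\sigma)$ fails to obey one of $p$ and $q$ at $\sigma$.
\end{itemize}
This set is dense by Lemma \ref{union}, and open by the first paragraph of this section. If $T'$ follows both $p$ and $q$, then the last two alternatives are impossible.
\end{proof}

\begin{cor}\label{recover}
\begin{enumerate}
\item If $G$ is generic on $\p_\delta$, then $p\in G$ if and only if $s_p\subseteq T$ and $T(\sigma)$ obeys $p$ at $\sigma$ for all $\sigma\in\dom(p)$. In particular, $G$ contains every bare condition whose stem is a subset of $T$.
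\item Let $\sigma\in J$. For each $p\in\p_\sigma$ there is a $\lambda$-formula $\varphi_p$ at $\sigma$ such that $\p_\sigma$ forces $p\in\dot G\leftrightarrow\dot T\models\varphi_p$. For each $\p_\sigma$-name $\dot B$ for a subset of $\lambda$, there is a $\lambda$-code $\Phi$ at $\sigma$ such that $\p_\sigma$ forces $\dot B=\Phi(\dot T)$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) The forward direction is clear. For the converse, by induction $p\res\sigma\in G_\sigma$ for all $\sigma\lhd\delta$, so $T$ follows $p$. Now any member of $G\cap D_p$ extends $p$.

(2) At each $\sigma$, the first assertion implies the second by Lemma \ref{cc}. The second assertion at earlier coordinates, applied to the clubs and graphs of $p$, lets us write the criterion in (1) as a $\lambda$-formula.
\end{proof}

\section{Density Lemmas}

A generic filter $G$ is \emph{$M$-generic} if $G\cap D\cap M\ne\emptyset$ for all dense $D\in M$. We write $\chi$ for a sufficiently large regular cardinal.

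\begin{lemma}\label{subclub}
Suppose that $\sigma\in J$, $\p_\sigma$ forces that $\lambda$ is regular, and $\dot C$ is a $\p_\sigma$-name for a club in $\lambda$. Then there is a name $\dot E$ for a club subset of $\dot C$ such that for all $\gamma<\lambda$, the club $(\gamma+1)\cup\dot E$ has codes as in Definition \ref{conditions}(3), valid below every condition.
\end{lemma}

\begin{proof}
Let $\langle M_\alpha:\alpha<\lambda\rangle$ be a continuous increasing chain of elementary substructures of $H(\chi)$ containing $\Jcal$, $\sigma$, $\p_\sigma$, and $\dot C$, with $\alpha\subseteq M_\alpha$ and $|M_\alpha|\le|\alpha|+\omega$. Let $\dot E$ name the set of $\alpha$ such that $M_\alpha\cap\lambda=\alpha$ and the generic filter is $M_\alpha$-generic. This is forced to be a club subset of $\dot C$.

Let $\mu\in S\cap\lambda$. We may assume that $M_\mu\cap\lambda=\mu$, since otherwise $\mu\notin\dot E$ is forced. For a $\lambda$-formula $\varphi\in M_\mu$, let $\varphi^\mu$ be obtained by hereditarily deleting the conjuncts and disjuncts which are not in $M_\mu$. This is a $\mu$-formula. If the generic filter is $M_\mu$-generic, then every true disjunction in $M_\mu$ has a true disjunct in $M_\mu$, and dually for conjunctions. In that case $T\models\varphi$ if and only if $T\models\varphi^\mu$. So when $\mu\in\dot E$, the statement $\alpha\in\dot E$, for $\alpha<\mu$ with $M_\alpha\cap\lambda=\alpha$, is equivalent to the $\mu$-formula
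\[
\bigwedge_{D\in M_\alpha\text{ dense}}\ \bigvee_{p\in D\cap M_\alpha}\varphi_p^\mu ,
\]
where each $\varphi_p$ is chosen in $M_\mu$. This gives codes for $\dot E$, and they are easily modified to add the initial segment $\gamma+1$.
\end{proof}

\begin{lemma}\label{generic}
Let $\sigma\lhd\delta$, suppose that $\p_\sigma$ forces that $\lambda$ is regular, and let $G$ be generic on $\p_\delta$.
\begin{enumerate}
\item For every club $C\subseteq\lambda$ in $V[G_\sigma]$, the set $I_{T,\sigma}\setminus C$ is bounded in $\lambda$.
\item For every graph $\Gamma$ on $\lambda$ in $V[G_\sigma]$, the function $g_{T,\sigma}$ is almost $\Gamma$-free.
\item If $\p_\sigma$ forces that $S\cap\lambda$ is stationary, then $g_{T,\sigma}$ is onto $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
These are density arguments. Fix $p$, and assume without loss of generality that $\sigma\in\dom(p)$. Changing a single coordinate does not affect Definition \ref{conditions}(4).

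For (1), intersect $\dot E_{p,\sigma}$ with $(\gamma+1)\cup\dot E$, where $\gamma$ is above $I_{p,\sigma}$ and $\dot E$ is given by Lemma \ref{subclub}. For (2), make $z_{p,\sigma}$ non-empty and add $\dot\Gamma$ to $\dot\Gamma_{p,\sigma}$. For (3), let $\alpha<\lambda$. Extend $p\res\sigma$ to force, for some $a\in S\cap\lambda$ above $\alpha$ and $z_{p,\sigma}$, that $a$ is in $\Lim(\dot E_{p,\sigma})$ and is closed under $\dot\Gamma_{p,\sigma}$. Then add $a$ to $I_{p,\sigma}$, add $a$ and $\alpha$ to $z_{p,\sigma}$, and add $(a,\alpha)$ to $g_{p,\sigma}$.
\end{proof}

A condition $w$ is \emph{decided} if for all $\sigma$ and all $\alpha\in z_{w,\sigma}$, $w\res\sigma$ decides the countable set $\dot\Gamma_{w,\sigma}(\alpha)$.

\begin{lemma}\label{decided}
The decided conditions are dense, and the limit of a descending $\omega$-sequence of decided conditions is decided.
\end{lemma}

\begin{proof}
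Given $p_n$, use Lemma \ref{closed} to find $p_{n+1}\le p_n$ which decides the countably many sets $\dot\Gamma_{p_n,\sigma}(\alpha)$ with $\alpha\in z_{p_n,\sigma}$. The limit of any sequence with this property is decided.
\end{proof}

\section{Preserving Cardinals, 1}

In this section we state the preservation theorem and derive the Main Theorem from it. Except in that derivation, we assume from now on that $J\subseteq\lambda$. Then $\Jcal$ can be viewed as a subset of $V_\lambda$, the domain and stem of a condition belong to $V_\lambda$, and $\p_\delta\subseteq H(\lambda^+)$ by Lemma \ref{cc}.

A \emph{model of height $\theta$}, where $\theta\in S\cap\lambda$, is a $\Sigma_1$-elementary substructure $N$ of $(H(\lambda^+),\in)$ such that $|N|=\theta$ and $N\cap V_\lambda=V_\theta$. If $q\in N$ is a condition, then $\dom(q)$ and $s_q$ are in $V_\theta$, and the names of its graphs and clubs are in $N$.

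\begin{defn}
Let $N$ be a model of height $\theta$. A condition $m\in\p_\delta$ is a \emph{master condition for $N$} if:
\begin{enumerate}
\item $\dom(m)=\{\sigma\in J\cap\theta:\sigma\lhd\delta\}$, and $s_m$ consists just of the marker $\theta$ at each $\sigma\in\dom(m)$;
\item for $\sigma\in\dom(m)$, $m\res\sigma$ forces that $\theta\subseteq\dot E_{m,\sigma}$, and that every member of $\dot E_{m,\sigma}\setminus\theta$ is a limit point of every club of $\lambda$ in $N[\dot G_\sigma]$ and is closed under every graph on $\lambda$ in $N[\dot G_\sigma]$.
\end{enumerate}
We call $m$ \emph{exact} if for every $r\le m$ and every maximal antichain $A\in N$ of $\p_\delta$, there are $r'\le r$ and $q\in N\cap\p_\delta$ such that $q$ extends a member of $A\cap N$ and $s_{r'}\cap V_\theta=s_q$.

Let $(R_\delta)$ be the statement that every member of $H(\lambda^+)$ belongs to a model which has an exact master condition in $\p_\delta$.
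\end{defn}

We will use the following observation twice. It applies to a condition $q$, a stem $s$, and any generic filter containing $q\res\sigma$.

\begin{itemize}
\item[$(\dagger)$] Suppose that the part of $s(\sigma)$ below $\theta$ is $s_q(\sigma)$, and that each member of $I_{s,\sigma}\setminus\theta$ is a limit point of $E_{q,\sigma}$ and is closed under $\Gamma_{q,\sigma}$. Then $s(\sigma)$ obeys $q$ at $\sigma$.
\end{itemize}

Indeed, the larger endpoint of an offending edge would be a marker which is at least $\theta$, and such a marker is not adjacent to any smaller ordinal.

\begin{lemma}\label{master}
Let $m\in\p_\delta$ be a master condition for $N$.
\begin{enumerate}
\item $m$ is compatible with every $q\in N\cap\p_\delta$.
\item If $m$ is exact, then it forces that the generic filter meets $A\cap N$ for every maximal antichain $A\in N$.
\end{enumerate}
Consequently, $(R_\delta)$ implies that $\p_\delta$ forces that $\lambda$ is regular and $S\cap\lambda$ is stationary.
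\end{lemma}

\begin{proof}
(1) The markers of $q$ are below $\theta$, and $\theta$ is a limit point of the clubs of $q$. So Lemma \ref{union} applies.

(2) The conditions $r'$ and $q$ in the definition of exactness are compatible, by $(\dagger)$ and Lemma \ref{union}.

For the last statement, let $q\in\p_\delta$ and $\gamma<\lambda$, and let $\dot F$ name a function from $\lambda$ to $\lambda$. Apply $(R_\delta)$ to a set which codes $q$, $\gamma$, and a sequence of maximal antichains deciding the values of $\dot F$, together with the values decided. By (1) and (2), an extension of $q$ forces that some $\theta\in S\cap\lambda$ above $\gamma$ is closed under $\dot F$.
\end{proof}

\begin{thm}\label{key}
If $\kappa$ is $\Pi^2_1$-indescribable, then $(R_\infty)$ holds for every index system over $\kappa$ with $J\subseteq\kappa$.
\end{thm}

\begin{proof}[Proof of the Main Theorem from Theorem \ref{key}]
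Take an index system over $\kappa$ with $J=\kappa^+$ in its usual order, and let $G$ be generic on $\p_\infty$. For $\tau<\kappa^+$, relabelling the coordinates makes $\p_\tau$ the last forcing of an index system to which Theorem \ref{key} applies. So $\p_\tau$ forces that $\kappa$ is regular and $S\cap\kappa$ is stationary.

The forcing $\p_\infty=\bigcup_{\tau<\kappa^+}\p_\tau$ is $\kappa^+$-c.c., so every subset of $\kappa$ in $V[G]$ lies in some $V[G_\tau]$. Hence $\kappa$ is regular in $V[G]$. Since $\p_\infty$ is $\omega_1$-closed and $\p_0=\Col(\omega_1,{<}\kappa)$, $V[G]$ satisfies \textsf{CH} and $\kappa=\omega_2$. Any $\kappa$-sequence of graphs on $\kappa$ lies in some $V[G_\tau]$. By Lemma \ref{generic}, $g_{T,\tau}$ is onto $\kappa$ and is almost free for each of them. So $(**)$ holds by Lemma \ref{graphs}.

Finally, add a Cohen subset of $\omega_3$. This forces $2^{\omega_2}=\omega_3$ and adds no subsets of $\omega_2$, so it preserves \textsf{CH} and $(**)$. Now apply Theorems \ref{AB} and \ref{MTthm}.
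\end{proof}

The large cardinal enters the proof of Theorem \ref{key} only through the next lemma. For an index system $\Jcal$ over $\lambda$, let $\Acal(\Jcal)$ be the structure $(H(\lambda^+),\in,\Jcal,O)$, where $O$ is the set of triples $(\delta,q,p)$ with $q\le p$ in $\p_\delta$. By Lemma \ref{cc}, the forcing relations for statements about nice names, including statements of the form $\dot T\models\varphi$, are definable in $\Acal(\Jcal)$ in the usual way. In particular, $(R_\delta)$ is a first-order property of $\delta$ in this structure.

\begin{lemma}\label{reflect}
Let $\kappa$ be $\Pi^2_1$-indescribable, let $\Jcal$ be an index system over $\kappa$ with $J\subseteq\kappa$, and let $y\in H(\kappa^+)$. Then there is a model $N\prec\Acal(\Jcal)$ of some height $\theta$ such that $y\in N$, $\bar\Jcal=\Jcal\cap V_\theta$ is an index system over $\theta$, and the transitive collapse of $N$ is an elementary substructure of $\Acal(\bar\Jcal)$.
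\end{lemma}

\begin{proof}
Take a transitive $M\prec\Acal(\Jcal)$ of size $\kappa$ with $V_\kappa\cup\{y\}\subseteq M$. Fix a bijection $F:V_\kappa\to M$ with $F((0,x))=x$ for all $x\in V_\kappa$. Let $B\subseteq V_\kappa$ code the pullback of the structure $M$ along $F$. Consider the statement that $\kappa$ is inaccessible, $\Jcal$ is an index system over $\kappa$, and the structure coded by $B$ is isomorphic to a transitive elementary substructure of $\Acal(\Jcal)$.

Members of $H(\kappa^+)$ are coded by subsets of $V_\kappa$. The relation $O$ and the satisfaction relation of $\Acal(\Jcal)$ are the unique subsets of $H(\kappa^+)$ satisfying their recursive definitions, and these definitions quantify only over $H(\kappa^+)$. So the statement is $\Pi^2_1$ over $(V_\kappa,\in,\Jcal,B)$. It therefore reflects to some $\theta$ in the club of limit ordinals for which $y\in F[V_\theta]\prec M$. Let $N=F[V_\theta]$.
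\end{proof}

\section{Preserving Cardinals, 2}

This section is devoted to the proof of Theorem \ref{key}. We argue by induction on the order type of $(J,\lhd)$, so we may assume $(R_\sigma)$ for all $\sigma\in J$. Given $y\in H(\kappa^+)$, fix $N$, $\theta$, and $\bar\Jcal$ as in Lemma \ref{reflect}. We will find an exact master condition for $N$ in $\p_\infty$.

Let $\bar J=J\cap\theta$, and let $\pb_\delta$ denote the forcings of the system $\bar\Jcal$. A first-order statement about members of $N$ holds in $\Acal(\Jcal)$ if and only if it holds of their collapses in $\Acal(\bar\Jcal)$, and the collapse fixes each member of $V_\theta$. We refer to this fact as \emph{reflection}. It implies that $\bar\Jcal$ satisfies $(R_\sigma)$ for $\sigma\in\bar J$. Thus for $\sigma\in\bar J$, $\p_\sigma$ forces that $\kappa$ is regular, and $\pb_\sigma$ forces that $\theta$ is regular and $S\cap\theta$ is stationary. For $\sigma\in\bar J$ and $\rho\lhd\sigma$, we have $k_\sigma(\rho)<\theta$ if and only if $\rho<\theta$. So the two systems have the same $\mu$-formulas at $\sigma$ for $\mu\le\theta$.

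Fix a well-ordering $<_\chi$ of $H(\chi)$, and use it for all choices of names below.

\bigskip

\textbf{The induction.} By recursion on $\delta\in\bar J\cup\{\infty\}$ we define a master condition $m_\delta\in\p_\delta$ for $N$, and an order-preserving map $v\mapsto v\up$ from $\pb_\delta$ to the conditions below $m_\delta$. Both commute with restriction to members of $\bar J$. At the same time we prove:
\begin{itemize}
\item[(I$_\delta$)] good pairs at $\delta$ can be amalgamated, in the sense of Claim D below;
\item[(II$_\delta$)] $m_\delta$ is exact;
\item[(III$_\delta$)] if $\delta\ne\infty$ and $G$ is generic on $\p_\delta$ with $m_\delta\in G$, then $\bar G=\{v\in\pb_\delta:v\up\in G\}$ is a $V$-generic filter on $\pb_\delta$, and the union of its stems is $T\cap V_\theta$.
\end{itemize}
The theorem follows from (II$_\infty$). Fix $\delta$, and assume all of this at every $\sigma\in\bar J$ with $\sigma\lhd\delta$.

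\bigskip

\textbf{Definition of $m_\delta$.} We need only specify the club at each such $\sigma$. Let $\dot C$ name the set of ordinals below $\kappa$ which are limit points of all clubs in $N[\dot G_\sigma]$ and are closed under all graphs in $N[\dot G_\sigma]$. This is a club, since $|N|<\kappa$. By (II$_\sigma$), Lemma \ref{master}(2), and the elementarity of $N$, $m_\sigma$ forces $\theta\in\dot C$. Let the club at $\sigma$ be $(\theta+1)\cup\dot E$, with $\dot E\subseteq\dot C$ as in Lemma \ref{subclub}. No coordinate is active below $\theta$, and the domain has size at most $\theta$. So $m_\delta$ is a master condition for $N$.

\bigskip

\textbf{Definition of $v\up$.} For $v\in\pb_\delta$, let $v\up$ have domain $\dom(m_\delta)$ and stem $s_v\cup s_{m_\delta}$. Its graph and club at $\sigma$ are
\[
\Gamma_{v,\sigma}\qquad\text{and}\qquad E_{v,\sigma}\cup(E_{m_\delta,\sigma}\setminus\theta),
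\]
where the names in $v$ are interpreted by the filter $\bar G_\sigma$ of (III$_\sigma$). Since $(v\res\sigma)\up$ forces that $v\res\sigma\in\bar G_\sigma$, Definition \ref{conditions}(2) holds. For (3), use the codes of $v$ if $\mu<\theta$. If $\mu\ge\theta$, combine the code of $m_\delta$ with the $\theta$-code for $\dot E_{v,\sigma}$ given by Corollary \ref{recover}(2). Clause (4) is inherited from $v$ if $\mu<\theta$, follows from $|\dom(v)|<\theta$ if $\mu=\theta$, and is trivial if $\mu>\theta$.

The graphs of $v\up$ have no edges outside of $\theta$. Hence, for any generic filter containing $(v\res\sigma)\up$:
\begin{itemize}
\item[$(\ddagger)$] a triple which obeys $m_\delta$ at $\sigma$ obeys $v\up$ at $\sigma$ if and only if its part below $\theta$ obeys $v$ at $\sigma$.
\end{itemize}
It is now clear that $v\up\le m_\delta$ and that the map preserves order.

\bigskip

\textbf{Definition of the clubs $C_\sigma$.} Let $\langle K_\alpha:\alpha<\theta\rangle$ be any continuous increasing chain of elementary substructures of $(H(\chi),\in,<_\chi)$ of size less than $\theta$, with $N,\Jcal\in K_0$, $\alpha\subseteq K_\alpha$, and $K_\alpha\in K_{\alpha+1}$. Statement (I$_\delta$) is asserted for every such chain. Let $K$ be the union of the chain.

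If $K_b\cap\theta=b$, then each member of $K_b$ of size less than $\theta$ is a subset of $K_b$. This applies to the power set of $K_\alpha$ for $\alpha<b$. So if also $b\in S$, then $K_b$ is closed under sequences of length less than $b$, and $K_b\cap V_\theta=V_b$. Similarly, $K$ is closed under countable sequences.

By recursion on $\sigma\in\bar J$, let $\dot C_\sigma$ be a $\pb_\sigma$-name for the set of $b<\theta$ such that:
\begin{itemize}
\item $\sigma<b$, $K_b\cap\theta=b$, and the generic filter on $\pb_\sigma$ is $K_b$-generic;
\item for all $\rho\in J\cap b$ with $\rho\lhd\sigma$, both $b\in\dot C_\rho$ and $I_{\dot T,\rho}\setminus b\subseteq\dot C_\rho$.
\end{itemize}
By Lemma \ref{generic}(1) and the regularity of $\theta$ in the extension, $\dot C_\sigma$ is forced to be a club in $\theta$. We record a consequence of the definition:
\begin{itemize}
\item[$(\S)$] if $v\in\pb_\sigma$ forces $b\in\dot C_\sigma$, $\rho\lhd\sigma$, and $\rho<b$, then $v\res\rho$ forces $\{b\}\cup(I_{v,\rho}\setminus b)\subseteq\dot C_\rho$.
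\end{itemize}

\bigskip

\textbf{Definition of good pairs.} Let $w\in\p_\delta$ and $v\in\pb_\delta$. Define
\begin{align*}
d(w)&=\{\sigma\in\bar J:z_{w,\sigma}\ne\emptyset\},\\
e(w)&=d(w)\cup\{\sigma\in\bar J:\sigma\text{ is active below $\theta$ in $w$}\}.
\end{align*}
The set $d(w)$ is countable, and both $e(w)$ and $s_w\cap V_\theta$ belong to $V_\theta$. For $\sigma\in d(w)$, a pair $(\alpha,\sigma)$ is a \emph{task} of $(w,v)$ if $\alpha\in z_{v,\sigma}\setminus z_{w,\sigma}$. It is a \emph{new point} if $\alpha\in\dom(g_{v,\sigma})\setminus\dom(g_{w,\sigma})$. Tasks are ordered lexicographically, first by $\alpha$ and then by $\lhd$.

The pair $(w,v)$ is \emph{good at $\delta$} if:
\begin{enumerate}
\item[(G1)] $w\in K$, $w$ is decided, $w\le m_\delta$, and $s_w\cap V_\theta\subseteq s_v$;
\item[(G2)] for all $\sigma\in\dom(v)$ and all generic filters on $\p_\sigma$ containing $w\res\sigma$ and $(v\res\sigma)\up$, we have $I_{v,\sigma}\subseteq\Lim(E_{w,\sigma})$;
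\item[(G3)] if $(a,\sigma)$ is a new point, then it is a task, $w\res\sigma$ forces that $a$ is not $\dot\Gamma_{w,\sigma}$-adjacent to any member of $z_{w,\sigma}$, and $v\res\sigma$ forces $a\in\dot C_\sigma$;
\item[(G4)] if $(a,\sigma)$ is a new point and there is a task $(\alpha,\rho)$ with $\alpha<a$, then $w\in K_a$.
\end{enumerate}
If $(w,v)$ is good at $\delta$ and $\sigma\in d(w)$, then $(w\res\sigma,v\res\sigma)$ is good at $\sigma$. For (G4), note that $w\in K_a$ implies $\sigma\in K_a$.

\bigskip

\textbf{Claim A:} Suppose that $(w,v)$ satisfies (G1), at $\delta$ or at an earlier stage in $\bar J$. Suppose that whenever $\sigma\in e(w)$ and
\[
a\in(I_{v,\sigma}\setminus I_{w,\sigma})\cup(\dom(g_{v,\sigma})\setminus\dom(g_{w,\sigma})),
\]
we have $w\in K_a$ and $v\res\sigma\Vdash a\in\dot C_\sigma$. Then $(w,v)$ is good.

\emph{Proof:} Property (G4) is immediate. If $(a,\sigma)$ is a new point, then $z_{w,\sigma}$ and the decided sets of neighbors of its members are countable elements of $K_a$, and hence subsets of $K_a$. As $a\notin K_a$, (G3) follows.

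For (G2), we may assume that $\sigma$ is active below $\theta$ in $w$, and we need only consider $a\in I_{v,\sigma}\setminus I_{w,\sigma}$. Let $G$ be a generic filter as in (G2). Since $\theta\in I_{w,\sigma}$, the set $E_{w,\sigma}\cap\theta$ is unbounded in $\theta$ and equals $\Phi(T\cap V_\theta)$ for a $\theta$-code $\Phi\in K_a$. By (III$_\sigma$), it belongs to $K_a[\bar G]$. But $a\in C_\sigma$, so $K_a[\bar G]\cap\theta=a$. Hence $a\in\Lim(E_{w,\sigma})$. This proves Claim A.

\bigskip

\textbf{Claim B:} Let $\sigma\in\bar J$, $\sigma\lhd\delta$, and $b\in S\cap\theta$. Suppose that $v_0\in\pb_\sigma$ forces $b\in\dot C_\sigma$, and that $w_0\in K_b\cap\p_\sigma$ extends $m_\sigma$ and is compatible with $v_0\up$. Let $D\in K_b$ be dense open in $\p_\sigma$. Then there is a good pair $(w',v')$ at $\sigma$ such that $w'\le w_0$, $v'\le v_0$, $w'\in D\cap K_b$, and
\[
s_{w'}\cap V_\theta=s_{v'}\cap V_b.
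\]

\emph{Proof:} We build descending sequences of conditions $w_n\in K_b$ and $v_n\in\pb_\sigma$ such that $w_n$ is compatible with $v_n\up$. Given $w_n$ and $v_n$, let $t=s_{v_n}\cap V_b$. By Definition \ref{conditions}(4), $t\in V_b\subseteq K_b$. Let $W$ be the set of $u\in\pb_\sigma$ for which there is a decided $x\le w_n$ in $D$ such that:
\begin{itemize}
\item $t\subseteq s_x$ and $s_x\cap V_\theta\subseteq s_u$;
\item $x$ is compatible with $u_1\up$ for every $u_1\le u$.
\end{itemize}
Then $W$ is open and belongs to $K_b$.

Let $G$ be generic on $\p_\sigma$ and contain $w_n$ and $v_n\up$. We check that $\bar G$ meets $W$. Choose a decided $x\in G\cap D$ below $w_n$ and $v_n\up$. For densely many $u\in\pb_\sigma$, either $x$ is incompatible with $u\up$ or the second item above holds. By (III$_\sigma$), $\bar G$ contains such a $u$, and the first alternative is impossible for it. By Corollary \ref{recover}(1), $\bar G$ also contains a bare condition with stem $s_x\cap V_\theta$. A common extension of these two conditions in $\bar G$ lies in $W$.

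Since $v_0\in\bar G$, the filter $\bar G$ is $K_b$-generic. So there is $u\in\bar G\cap W\cap K_b$. Let $w_{n+1}\in K_b$ witness that $u\in W$, and let $v_{n+1}$ extend $u$ and $v_n$. This completes the recursion.

Let $w'$ and $v'$ be the limits of the two sequences. Then $w'$ is decided and lies in $D\cap K_b$. So $s_{w'}\cap V_\theta\subseteq V_b$, and the displayed equation follows from the construction. Also $e(w')\subseteq b$. Thus any ordinal $a$ which occurs in the hypothesis of Claim A, at a coordinate $\rho\in e(w')$, belongs to $I_{v',\rho}\setminus b$. For such $a$ we have $w'\in K_a$, and $v'\res\rho$ forces $a\in\dot C_\rho$ by $(\S)$. So $(w',v')$ is good. This proves Claim B.

\bigskip

\textbf{Claim C:} Suppose that $(w,v)$ is good at $\delta$ and has least task $(\alpha,\sigma)$. Then there is a good pair $(w^*,v^*)$ at $\delta$, with $w^*\le w$ and $v^*\le v$, all of whose tasks are greater than $(\alpha,\sigma)$.

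\emph{Proof:} By (I$_\sigma$), $w\res\sigma$ is compatible with $(v\res\sigma)\up$. We first choose an ordinal $b$ and a condition $v_0$.

Case 1: There is a new point $(a,\rho)$ with $a>\alpha$ and $\rho\unrhd\sigma$. Let $b$ be the least such $a$, and let $v_0=v\res\sigma$. Then $b\in S$, and $w\in K_b$ by (G4). In particular $\sigma<b$, so $v_0$ forces $b\in\dot C_\sigma$ by (G3) and $(\S)$.

Case 2: There is no such new point. Take a generic filter $G$ on $\p_\sigma$ containing $w\res\sigma$ and $(v\res\sigma)\up$. As $S\cap\theta$ is stationary in $V[\bar G]$, there is $b\in S\cap C_\sigma$ above $\alpha$ with $w\in K_b$. Choose $v_0\le v\res\sigma$ in $\bar G$ which forces $b\in\dot C_\sigma$.

In either case, apply Claim B to $w\res\sigma$ and $v_0$. We obtain a good pair $(w',v')$ at $\sigma$ such that $w'\in K_b$ decides both the set $\dot\Gamma_{w,\sigma}(\alpha)$ and the statement $\alpha\in\Lim(\dot E_{w,\sigma})$. Let $v^*=v'\cat v$. Obtain $w^*$ from $w'\cat w$ by adding $\alpha$ to $z_{w,\sigma}$ and, if $(\alpha,\sigma)$ is a new point, also adding $\alpha$ to $I_{w,\sigma}$ and $(\alpha,g_{v,\sigma}(\alpha))$ to $g_{w,\sigma}$.

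We check that $w^*$ is a condition below $w$. This is clear unless $(\alpha,\sigma)$ is a new point, so assume that it is. The ordinal $g_{v,\sigma}(\alpha)$ is in $z_{v,\sigma}\cap\alpha$, so it is in $z_{w,\sigma}$ by the minimality of the task. By (G3), $\alpha$ is therefore forced to be $\dot\Gamma_{w,\sigma}$-free in $g_{w^*,\sigma}$. By (I$_\sigma$), $w'$ is compatible with $(v')\up$, so (G2) shows that $w'$ decides $\alpha\in\Lim(\dot E_{w,\sigma})$ positively. Hence $w^*\le w$.

The condition $w^*$ is decided and belongs to $K_b$, and (G1) holds. Property (G2) is inherited from $(w',v')$ before $\sigma$, and from $(w,v)$ at the other coordinates.

Consider a task or new point $(a,\rho)$ of $(w^*,v^*)$. If $\rho\lhd\sigma$, then $\rho<b$, and so $a\ge b$ by the equation in Claim B. If $\rho\unrhd\sigma$, then $(a,\rho)$ is a task of $(w,v)$ other than $(\alpha,\sigma)$. So every task is greater than $(\alpha,\sigma)$. By the choice of $b$, every new point $(a,\rho)$ with $a>\alpha$ has $a\ge b$, which gives (G4). Finally, (G3) is inherited at all coordinates other than $\sigma$. A new point $(a,\sigma)$ has $a\ge b$, so $a\notin K_b$, while $z_{w^*,\sigma}$ and the decided sets of neighbors of its members are subsets of $K_b$. So (G3) holds at $\sigma$ as well. This proves Claim C.

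\bigskip

\textbf{Claim D:} If $(w,v)$ is good at $\delta$, then there are $v'\le v$ and a common extension $w'$ of $w$ and $(v')\up$ such that $s_{w'}\cap V_\theta=s_{v'}$.

\emph{Proof:} First assume that $(w,v)$ has no tasks. Then it has no new points, by (G3). The set $s=s_w\cup s_v$ is consistent, contains the stem of $v\up$, and satisfies $s\cap V_\theta=s_v$. We verify the hypothesis of Lemma \ref{union} for $w$ and $v\up$ at a coordinate $\sigma\in\dom(m_\delta)$. The triple $s(\sigma)$ obeys $v\up$ by $(\ddagger)$. It obeys $w$ by (G2), because either $g_{s,\sigma}=g_{w,\sigma}$ or the graph of $w$ at $\sigma$ is empty. So we can take $v'=v$.

It remains to show that every good pair extends to a good pair with no tasks. Suppose that $(w,v)$ does not. We construct a descending sequence $\langle(w_i,v_i):i<\omega_1\rangle$ of good pairs, starting with $(w,v)$ and using Claim C at successor steps.

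At a limit ordinal $i$, we take limits along a cofinal $\omega$-sequence in $i$. The resulting stems are the unions of the earlier stems, so the tasks and new points do not depend on the sequence chosen. Each of them is a task or new point, respectively, of $(w_j,v_j)$ for all large $j<i$. If the hypothesis of (G4) holds for some $a$, let $a_0$ be the least such. Then $w_j\in K_{a_0}$ for all large $j<i$. Choose the cofinal sequence among these $j$. Since $a_0\in S$ and $K_{a_0}\cap\theta=a_0$, we get $w_i\in K_{a_0}$, which gives (G4). Properties (G1) and (G3) pass to the limit directly. So does (G2), since markers have uncountable cofinality in all of the generic extensions.

Let $x_i$ be the least task of $(w_i,v_i)$. By Claim C and the previous paragraph, the sequence $\langle x_i:i<\omega_1\rangle$ is strictly increasing. For each limit ordinal $i$, $x_i$ is a task of $(w_j,v_j)$ for some $j<i$. By the pressing down lemma, a single $j$ works for uncountably many $i$. But a pair has only countably many tasks. This contradiction proves Claim D, which is (I$_\delta$).

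\bigskip

\textbf{Claim E:} $m_\delta$ is exact.

\emph{Proof:} Let $A\in N$ be a maximal antichain of $\p_\delta$, and let $r\le m_\delta$. We may assume that $r$ is decided and extends a member of $A$. Let $t=s_r\cap V_\theta$ and $e=e(r)$. Consider the following statement about $A$, $t$, $e$, and $\delta$.
\begin{quote}
For every sequence $\langle\dot B_\sigma:\sigma\in e\rangle$, where $\dot B_\sigma$ is a nice $\p_\sigma$-name for a club, there is $v\in\p_\delta$ extending a member of $A$ such that $t\subseteq s_v$ and, for all $\sigma\in e$, $v\res\sigma$ forces
\[
(I_{v,\sigma}\setminus I_{t,\sigma})\cup(\dom(g_{v,\sigma})\setminus\dom(g_{t,\sigma}))\subseteq\dot B_\sigma.
\]
\end{quote}
For sequences in $N$, the condition $r$ is a witness, because it extends $m_\delta$. So by the elementarity of $N$, the statement is true in $\Acal(\Jcal)$. By reflection, it is true in $\Acal(\bar\Jcal)$ of the collapse $\bar A$ of $A$.

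Choose the chain $\langle K_\alpha:\alpha<\theta\rangle$ with $r\in K_0$, and apply the reflected statement to $\langle\dot C_\sigma:\sigma\in e\rangle$. We obtain $v\in\pb_\delta$ below a member of $\bar A$, and $(r,v)$ is good by Claim A. By Claim D, there are $r'\le r$ and $v'\le v$ with $s_{r'}\cap V_\theta=s_{v'}$. Thus $s_{v'}\in V_\theta$ is the stem of a condition which extends a member of $\bar A$. By reflection and elementarity, it is also the stem of a condition $q\in N\cap\p_\delta$ which extends a member of $A\cap N$. This proves Claim E, which is (II$_\delta$).

\bigskip

\textbf{Claim F:} (III$_\delta$) holds.

\emph{Proof:} Assume that $\delta\ne\infty$, so that $\bar\Jcal$ satisfies $(R_\delta)$. Let $A$ be any maximal antichain of $\pb_\delta$, and let $r\le m_\delta$. The main point is to find $q\in\pb_\delta$ below a member of $A$ such that $q\up$ is compatible with $r$.

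Let $t=s_r\cap V_\theta$. For $\sigma\in e(r)$, fix a $\theta$-code $\Phi_\sigma$ for $\dot E_{r,\sigma}$ as in Definition \ref{conditions}(3), and let $\dot B_\sigma$ be a nice $\pb_\sigma$-name for $\Phi_\sigma(\dot T)$. By $(R_\delta)$ for $\bar\Jcal$, there is a model $Y\subseteq H(\theta^+)$ of some height $\eta<\theta$ which contains $A$, $t$, $e(r)$, and $\langle\dot B_\sigma:\sigma\in e(r)\rangle$, and which has an exact master condition $\bar m\in\pb_\delta$. Note that $t,e(r)\in V_\eta$. We apply Lemma \ref{union} three times.

First, $r$ and $\bar m\up$ have a common extension $r_1$ with stem $s_r\cup s_{\bar m}$. Indeed, at coordinates in $\bar J$, the markers of $r$ below $\theta$ are below $\eta$, so this stem obeys $\bar m\up$ by $(\ddagger)$. To see that it obeys $r$, we need $\eta\in\Lim(E_{r,\sigma})$ for $\sigma\in\dom(\bar m)$. If $\sigma\notin e(r)$, then $\theta\subseteq E_{r,\sigma}$. If $\sigma\in e(r)$, then $E_{r,\sigma}\cap\theta=B_\sigma$ is a club of $\theta$ in $Y[\bar G_\sigma]$, and $\eta$ is a limit point of it because $\bar m$ is a master condition for $Y$.

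Next, let
\[
Z=\{s_q:q\in Y\cap\pb_\delta\text{ extends a member of }A\}.
\]
Then $Z\subseteq V_\eta$, so $Z\in V_\theta$. The condition $\bar m$ witnesses the following statement in $\Acal(\bar\Jcal)$: there is a condition $u$ at stage $\delta$, with stem $s_{\bar m}$ and with no coordinate active below $\eta$, below which the conditions $x$ satisfying $s_x\cap V_\eta\in Z$ are dense. The parameters of this statement are in $V_\theta$. So by reflection there is such a condition $u\in N\cap\p_\delta$.

The graphs of $u$ are empty, and $s_u\subseteq s_{r_1}$. A marker of $r_1$ at $\sigma\in\dom(u)$ is less than $\eta$, or is a marker of $u$, or is at least $\theta$. In each case it is a limit point of $E_{u,\sigma}$, in the last case because $r_1\le m_\delta$ and $u\in N$. So $r_1$ and $u$ are compatible. Fix $r_2\le r_1,u$ and $q\in Y\cap\pb_\delta$ below a member of $A$ such that $s_{r_2}\cap V_\eta=s_q$.

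Finally, $r_2$ is compatible with $q\up$. The stem of $q\up$ is contained in that of $r_2$. Since $r_2\le\bar m\up$, each marker of $r_2$ in $[\eta,\theta)$ at a coordinate $\sigma\in\dom(q)$ is a limit point of $E_{q,\sigma}$ and is closed under $\Gamma_{q,\sigma}$. By $(\dagger)$, applied at $\eta$, the part of $s_{r_2}(\sigma)$ below $\theta$ obeys $q$ at $\sigma$. Now apply $(\ddagger)$.

We have shown that if $G$ is generic on $\p_\delta$ and contains $m_\delta$, then $\bar G$ meets every dense open subset of $\pb_\delta$ in $V$. It is closed upwards, since $v\mapsto v\up$ preserves order. By $(\ddagger)$, $T\cap V_\theta$ follows each member of $\bar G$, relative to the filters $\bar G_\sigma$. So by Lemma \ref{follow}, for $v,v'\in\bar G$, any member of $\bar G\cap D_v\cap D_{v'}$ extends both $v$ and $v'$. Thus $\bar G$ is a generic filter. Each atom in $T\cap V_\theta$ belongs to a finite stem contained in $T\cap V_\theta$, and a bare condition $v$ with this stem has $v\up\in G$ by Corollary \ref{recover}(1). So the union of the stems in $\bar G$ is $T\cap V_\theta$. This proves Claim F.

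\bigskip

Claims D, E, and F complete the induction on $\delta$, and with it the proofs of Theorem \ref{key} and the Main Theorem.

\section{The Necessity of Large Cardinals}\label{lower}

Recall that $\Box(\omega_2)$ asserts the existence of clubs $C_\delta\subseteq\delta$, for limit ordinals $\delta<\omega_2$, such that $C_\varepsilon=C_\delta\cap\varepsilon$ whenever $\varepsilon\in\Lim(C_\delta)$, and which have no \emph{thread}. A thread is a club $C\subseteq\omega_2$ with $C\cap\varepsilon=C_\varepsilon$ for all $\varepsilon\in\Lim(C)\cap\omega_2$. If $\Box(\omega_2)$ fails, then $\omega_2$ is weakly compact in $L$ (Todor\v{c}evi\'{c} \cite[(1.10)]{T1}, building on work of Jensen).

\begin{thm}\label{square}
$(*)$ implies that $\Box(\omega_2)$ fails.
\end{thm}

\begin{proof}
Suppose that $\vec C$ is a $\Box(\omega_2)$-sequence. Fix a sequence $\vec\pi$ of injections $\pi_\nu:\nu+1\to\omega_1$, for $\nu<\omega_2$. For each $\beta<\omega_2$ and $i<\omega_1$, fix a continuous $\in$-chain $\langle M^{\beta,i}_\xi:\xi<\omega_1\rangle$ of countable elementary substructures of $H(\omega_3)$ containing $\beta$, $i$, $\vec C$, and $\vec\pi$. Each $\alpha\le\beta$ belongs to some $M^{\beta,i}_\xi$, and we call the least such $\xi$ the \emph{$(\beta,i)$-level} of $\alpha$. Only countably many ordinals have any given level. So there is a permutation $f_{\beta,i}$ of $\omega_2$ such that any two ordinals below $\beta$ with the same level lie in the same orbit. Let $h$ witness $(*)$ for the family of all integer powers of these permutations. Then for all $\beta$ and $i$, the set
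\[
X_{\beta,i}=\{\alpha<\beta:h(\alpha)<\beta\text{, and $\alpha$ and $h(\alpha)$ have the same $(\beta,i)$-level}\}
\]
is countable.

Let $D$ be the club of limit ordinals below $\omega_2$ which are closed under $h$ and $h^{-1}$. Call $\delta\in\Lim(D)$ \emph{rich} if it has countable cofinality and
\[
\min(C_\delta\setminus\alpha)=\min(C_\delta\setminus h(\alpha))
\]
for cofinally many $\alpha<\delta$. We claim that there are $\omega_2$ rich ordinals. If not, then by pressing down there are $\gamma<\omega_2$ and unboundedly many $\delta\in\Lim(D)$ such that this equation fails for all $\alpha\in(\gamma,\delta)$. Fix such a $\delta$, and let $\varepsilon\in\Lim(D)\cap(\gamma,\delta)$. For $\alpha\in D\cap(\gamma,\varepsilon)$ we have $\alpha\le h(\alpha)<\varepsilon$, so $C_\delta$ meets $[\alpha,\varepsilon)$. Hence $\varepsilon\in\Lim(C_\delta)$ and $C_\varepsilon=C_\delta\cap\varepsilon$. It follows that the union of the sets $C_\varepsilon$, for $\varepsilon\in\Lim(D)\cap(\gamma,\omega_2)$, is a thread. This proves the claim.

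For each rich $\delta$, choose an increasing cofinal sequence $\langle\alpha_n:n<\omega\rangle$ of ordinals satisfying the equation, and let $\nu_n$ be the common value of its two sides. The ordinals $h(\alpha_n)$ also converge to $\delta$, since $\delta\in\Lim(D)$. Choose $i(\delta)<\omega_1$ above all of the ordinals $\pi_{\nu_n}(\alpha_n)$ and $\pi_{\nu_n}(h(\alpha_n))$. Fix $i$ and $\beta$ such that $i(\delta)=i$ for uncountably many rich $\delta<\beta$. We show that each such $\delta$ is a limit point of $X_{\beta,i}$. This is a contradiction, since a countable set of ordinals has only countably many limit points.

Write $M_\xi$ for $M^{\beta,i}_\xi$. Let $\xi$ be least such that $M_\xi\cap\delta$ is cofinal in $\delta$, and let $\gamma\le\beta$ be the least ordinal in $M_\xi\setminus\delta$. By elementarity, $\gamma$ is a limit ordinal and $\delta\in\Lim(C_\gamma)$, so $C_\delta=C_\gamma\cap\delta$. The level $\zeta$ of $\gamma$ is at most $\xi$, and is zero or a successor. So by the minimality of $\xi$, the ordinals below $\delta$ of level less than $\zeta$ are bounded in $\delta$. Thus for all large $n$, both $\alpha_n$ and $h(\alpha_n)$ have level at least $\zeta$.

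Suppose that $\eta\ge\zeta$ and $M_\eta$ contains one of $\alpha_n$ and $h(\alpha_n)$. Since $C_\gamma\in M_\eta$, it contains $\nu_n$. Since $i\subseteq M_\eta$, it then contains the other one as well. So $\alpha_n\in X_{\beta,i}$ for all large $n$, as required.
\end{proof}

The link between $(*)$ and $\BA_{\omega_2}$ comes from \cite{MT}, and we include a proof of the next proposition only for completeness. The idea of covering a function by countably many increasing ones goes back to \cite{AS}; see also \cite{MSS}.

\begin{prop}\label{MAstar}
$\MA_{\omega_2}$ and $\BA_{\omega_2}$ together imply $(*)$.
\end{prop}

\begin{proof}
Let $\Fcal$ be given. Consider the forcing whose conditions are triples $(k,t,c)$ as follows. The function $t$ is an injection from a finite subset of $\omega_2$ into ${}^k2$. The function $c$ maps a finite set of pairs $(f,\alpha)$, with $f\in\Fcal$ and $\alpha,f(\alpha)\in\dom(t)$, into $\omega$. Whenever $c(f,\alpha)=c(f,\beta)$, we require
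\[
t(\alpha)<_{\mathrm{lex}}t(\beta)\iff t(f(\alpha))<_{\mathrm{lex}}t(f(\beta)).
\]
An extension may enlarge $k$, $\dom(t)$, and $c$, and must end-extend each $t(\alpha)$.

This forcing is c.c.c. By the $\Delta$-system lemma, an uncountable set of conditions has two members $p$ and $q$ which are isomorphic by a map fixing the ordinals and functions that they have in common. Here an isomorphism preserves $t$, $c$, and the relation $f(\alpha)=\beta$. Append $0$ to the strings of $p$, append $1$ to the strings at the remaining ordinals of $q$, and take the union of the colorings. To see that this is a condition, suppose that $c_p(f,\alpha)=c_q(f,\beta')$, where $\beta'$ is the image of $\beta$. Then $c_p(f,\alpha)=c_p(f,\beta)$. If $\alpha\ne\beta$, both comparisons are settled correctly by the first $k$ digits. If $\alpha=\beta\ne\beta'$, then $f(\beta')$ is the image of $f(\alpha)$ and differs from it, so the last digit settles both comparisons in the same direction.

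Meeting $\omega_2$ dense sets, we obtain distinct reals $x_\alpha\in(0,1)$, whose binary expansions are not eventually constant, and a total coloring $c:\Fcal\times\omega_2\to\omega$. We can arrange that $\{x_{\omega\cdot\xi+n}:n<\omega\}$ is dense in $(0,1)$ for each $\xi<\omega_2$. Then $X=\{x_\alpha:\alpha<\omega_2\}$ is $\omega_2$-dense without endpoints, and the map $x_\alpha\mapsto x_{f(\alpha)}$ is increasing on each color class of $c(f,\cdot)$. By $\BA_{\omega_2}$, there is a decreasing bijection $x_\alpha\mapsto x_{h(\alpha)}$ of $X$. Each color class contains at most one $\alpha$ with $f(\alpha)=h(\alpha)$, so $h$ witnesses $(*)$.
\end{proof}

\begin{cor}
If $(**)$ holds, or if $\MA_{\omega_2}$ and $\BA_{\omega_2}$ both hold, then $\omega_2$ is weakly compact in $L$.
\end{cor}

In particular, $(A)$ and $(B)$ cannot both hold when $\omega_2=\omega_2^L$. This accounts for the obstacle described at the end of Section 9 of \cite{K}. Over $L$, no combination of the iteration given there with fast club forcing can preserve $\omega_2$ and force both properties.

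Our results place the consistency strength of $(**)$, and of $\MA_{\omega_2}+\BA_{\omega_2}$, between a weakly compact and a $\Pi^2_1$-indescribable cardinal. We have not determined it exactly. We also do not know whether $\BA_{\omega_2}$ without Martin's axiom needs large cardinals, or whether $\BA_{\omega_3}$ is consistent with $2^\omega\ge\omega_3$.

\end{document}
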